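\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\begin{document}
\title{\textbf{Non-analyticity of the free boundary of plurisubharmonic envelopes}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the free boundary $\Gamma$ in the obstacle problem for the complex Monge-Amp\`ere equation,
\[
\begin{cases}
(\omega+\ddb U)^n=0\quad\text{in}\quad \Omega=\{U<f\},\\
U=f,\quad dU=df\quad\text{on}\quad\Gamma=\partial\Omega .
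\end{cases}
\]
We show that the higher regularity theorem of Kinderlehrer and Nirenberg, which covers $n=1$, fails for every $n\ge3$. There are real analytic data on a projective manifold for which $\Gamma$ is nondegenerate and $C^\infty$ but nowhere analytic, its Gevrey order being exactly $2$. The same phenomenon occurs for droplets in $\C^n$. For smooth data, $\Gamma$ can be nondegenerate and $C^k$, with $k$ arbitrarily large, but nowhere $C^\infty$.
\end{abstract}

\section{Introduction}
Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n$ and let $f\in C^\infty(X)$. The object of this paper is the envelope
\begin{equation}\label{env}
U=\sup\{V:\ V\text{ is $\omega$-plurisubharmonic},\ V\le f\},
\end{equation}
which solves the free boundary problem
\begin{equation}\label{fbp}
\begin{cases}
(\omega+\ddb U)^n=0\quad\text{in}\quad \Omega=\{U<f\},\\
U=f,\quad dU=df\quad\text{on}\quad\Gamma=\partial\Omega .
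\end{cases}
\end{equation}
Berman \cite{Be1} showed that the contact set $X\setminus\Omega$ carries the limiting Bergman measure of high powers of a Hermitian line bundle. The formulation \eqref{fbp} is discussed by Berman and Demailly \cite[Section 3.1]{BD}. For a weight $Q$ on $\C^n$, the corresponding objects \cite{Be2} are the extremal function
\[
V_Q=\sup\{V:\ V\text{ is psh on }\C^n,\ V\le \log^+|Z|+O(1),\ V\le Q\}
\]
and the droplet $D_Q=\{V_Q=Q\}$.

For $n=1$, \eqref{fbp} is the classical obstacle problem. Caffarelli \cite{Ca} proved that the free boundary is $C^1$ near its regular points. Kinderlehrer and Nirenberg \cite{KN} proved that it is then smooth for smooth data and analytic for analytic data. Sakai \cite{Sa} also classified the singular points in the analytic case. Analyticity of the edge of the droplet is a basic tool in the theory of random normal matrices, for instance in the proof of edge universality by Hedenmalm and Wennman \cite{HW}.

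For $n\ge2$ the equation is degenerate throughout $\Omega$. The optimal regularity $U\in C^{1,1}$ is due to Berman \cite{Be1} for integral classes, and to Tosatti \cite{To} and Chu and Zhou \cite{CZ} for all K\"ahler classes. Much less is known about $\Gamma$. Ross and Witt Nystr\"om \cite{RW2} proved that the free boundary is smooth for envelopes with a small prescribed Lelong number along a compact submanifold. In Molag's recent work on edge universality in $\C^n$ \cite{Mo}, smoothness of $\partial D_Q$ is taken as a hypothesis. For the real Monge-Amp\`ere obstacle problem with positive right-hand side, higher regularity was established by Huang, Tang and Wang \cite{HTW}.

The closest negative result that we know concerns a fixed boundary. Using \cite{CFH}, Hu \cite{Hu} found geodesics of K\"ahler potentials with analytic endpoints which have many derivatives but are not smooth. His obstruction lies in a finite jet along one leaf of the Monge-Amp\`ere foliation. It does not exclude analyticity on a dense open set, and it says nothing about solutions that are already $C^\infty$.

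This leaves the question whether the theorem of Kinderlehrer and Nirenberg holds for \eqref{fbp}, at least outside a small exceptional set. We answer it negatively for $n\ge3$, in a situation where every point of $\Gamma$ is regular. For $3\le k\le\infty$, call $\Gamma$ \emph{nondegenerate of class $C^k$} if $\Omega$ is a nonempty open set with $C^k$ boundary, $U|_{\bar\Omega}\in C^k(\bar\Omega)$, and
\begin{itemize}
\item[(I)] $\omega+\ddb f>0$ on $X\setminus\Omega$;
\item[(II)] $\omega+\ddb (U|_{\bar\Omega})$ has rank $n-1$ at every point of $\bar\Omega$;
\item[(III)] $C^{-1}\dist(\cdot,\Gamma)^2\le f-U\le C\dist(\cdot,\Gamma)^2$ in $\Omega$.
\end{itemize}
A function $h$ is of Gevrey class $G^s$ if locally $|\partial^\alpha h|\le C^{|\alpha|+1}(|\alpha|!)^s$; thus $G^1$ is the analytic class. A hypersurface is of class $G^s$ if it is locally a $G^s$ graph in analytic coordinates. By the implicit function theorem in $G^s$ \cite{Ko}, this does not depend on the coordinates.

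\begin{theorem}\label{thm1}
For every $n\ge3$ there are a projective manifold $X$ of dimension $n$, a real analytic K\"ahler form $\omega$ and a real analytic function $f$ on $X$ with the following properties. The free boundary $\Gamma$ is nondegenerate of class $C^\infty$, and it is of class $G^2$. No nonempty open subset of $\Gamma$ is of class $G^s$ with $s<2$. In particular, $\Gamma$ is nowhere analytic.
\end{theorem}

\begin{theorem}\label{thm2}
For every $n\ge3$ there are a continuous weight $Q:\C^n\to(-\infty,+\infty]$ and an open set $O\subset\C^n$ with the following properties. The weight satisfies $Q\ge2\log^+|Z|-C$, is real analytic on $\{Q<\infty\}=\{Z_1Z_2\ne0\}$, and is strictly psh on $D_Q\cap O$. The set $\partial D_Q\cap O$ is a nonempty $G^2$ hypersurface, and no nonempty open subset of it is of class $G^s$ with $s<2$.
\end{theorem}

\begin{theorem}\label{thm3}
For all integers $n\ge3$ and $k\ge3$ there are a projective manifold $X$ of dimension $n$, a smooth K\"ahler form $\omega$ and $f\in C^\infty(X)$ such that $\Gamma$ is nondegenerate of class $C^k$, but no nonempty open subset of $\Gamma$ is of class $C^\infty$.
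\end{theorem}

\begin{remark}
We reduce \eqref{fbp} to a family of planar obstacle problems by a partial Legendre transform. In pluripotential theory this transform goes back to Kiselman \cite{Ki}, and Ross and Witt Nystr\"om \cite{RW1} used it to pass between planar free boundaries and the homogeneous Monge-Amp\`ere equation. In our examples the planar non-contact sets are infinite strips, along which the data for nearby parameters drift apart. Linear drift produces the class $G^2$, and exponential drift produces finite smoothness. To pass from the linearized problem to the nonlinear one, we use potential theory in a complex parameter, as P\'erez-Marco \cite{PM} did for normal forms following Ilyashenko.
\end{remark}

\begin{remark}
The reduction needs two real parameters, so it does not decide the case $n=2$. Nor do we claim Theorem \ref{thm2} for a weight that is finite and analytic on all of $\C^n$.
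\end{remark}

Section 2 solves the planar problem and determines its regularity in the parameters. Theorems \ref{thm1} and \ref{thm2} are proved in Section 3, and Theorem \ref{thm3} in Section 4.

\section{Estimates for the planar model problem}
Put
\[
x_0=\frac\pi2,\qquad \psi(x)=\frac{x^2}2+x_0\cos x .
\]
Then $\psi'(x_0)=0$, $\psi''(x_0)=1$, and $\psi(x)>\psi(x_0)$ for $|x|<x_0$. Given a small function $\gamma$ on $\R$, we look for $h(\tau)$ near $x_0$ and for $u(x,\tau)$, even in $x$, such that
\begin{equation}\label{planar}
\begin{cases}
\Delta u=0\quad\text{for}\quad |x|<h(\tau),\\
u=\psi(x)+\gamma(\tau),\quad \nabla u=(\psi'(x),\gamma'(\tau))\quad\text{for}\quad |x|=h(\tau).
\end{cases}
\end{equation}
Write $h=x_0(1+\eta)$ and $x=s(1+\eta(\tau))$, and regard $A=u_x$, $B=u_\tau$ as functions of $(s,\tau)\in S=[-x_0,x_0]\times\R$. For $W=(A,B,\eta)$ we obtain the equation $\mathcal F(W)=(0,0,\gamma',0)$, where
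\begin{equation}\label{F}
\mathcal F(W)=\begin{pmatrix}
A_s+(1+\eta)B_\tau-s\eta'B_s\\
(1+\eta)A_\tau-s\eta'A_s-B_s\\
B(x_0,\cdot)\\
A(x_0,\cdot)-\psi'(x_0+x_0\eta)
\end{pmatrix}.
\end{equation}
We use H\"older spaces of bounded complex valued functions, with parity referring to $s$:
\begin{align*}
\mathcal X&=C^{1,\frac12}_{\rm odd}(S)\times C^{1,\frac12}_{\rm even}(S)\times C^{1,\frac12}(\R),\\
\mathcal Y&=C^{\frac12}_{\rm even}(S)\times C^{\frac12}_{\rm odd}(S)\times C^{1,\frac12}(\R)\times C^{1,\frac12}(\R).
\end{align*}
The norm of $\gamma$ is always that of $C^{2,\frac12}(\R)$. The map $\mathcal F:\mathcal X\to\mathcal Y$ is holomorphic, $\mathcal F(0)=0$, and its derivative at $0$ is
\[
\mathcal LW=\big(A_s+B_\tau,\ A_\tau-B_s,\ B(x_0,\cdot),\ A(x_0,\cdot)-x_0\eta\big).
\]

\begin{lemma}\label{lin}
The operator $\mathcal L:\mathcal X\to\mathcal Y$ is an isomorphism. If $\gamma=e^{i\lambda\tau}$ with $\lambda\in\R$ and $\mathcal LW=(0,0,\gamma',0)$, then
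\[
x_0\eta=M(\lambda)e^{i\lambda\tau},\qquad M(\lambda)=\lambda\tanh\frac{\pi\lambda}2 .
\]
\end{lemma}
\begin{proof}
If $\mathcal LW=0$, then $B$ is a bounded harmonic function vanishing on $\partial S$, so $B=0$. Then $A$ is constant and odd, so $A=0$ and $\eta=0$.

Now let $(f_1,f_2,f_3,f_4)\in\mathcal Y$. The barrier $x_0^2-s^2$ and the Schauder estimates give $w_1,w_2\in C^{2,\frac12}(S)$ with $\Delta w_j=f_j$ and zero boundary values. By uniqueness, $w_1$ is even and $w_2$ is odd. The pair
\[
A_1=\partial_sw_1+\partial_\tau w_2,\qquad B_1=\partial_\tau w_1-\partial_sw_2
\]
satisfies the first two equations. Let $B_2\in C^{1,\frac12}(S)$ be the even harmonic function with boundary values $f_3-B_1(x_0,\cdot)$, and let $A_2=-\int_0^s\partial_\tau B_2\,ds'$. Since $\partial_sB_2(0,\cdot)=0$, we have $\nabla A_2=(-\partial_\tau B_2,\partial_sB_2)$, and hence $A_2\in C^{1,\frac12}_{\rm odd}(S)$. Thus $(A_1+A_2,B_1+B_2)$ satisfies the first three equations, and the fourth one defines $\eta$.

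For $\gamma=e^{i\lambda\tau}$, the pair $(A,B)$ is the gradient of $e^{i\lambda\tau}\cosh(\lambda s)/\cosh(\lambda x_0)$, which gives the formula for $\eta$.
\end{proof}

\begin{lemma}\label{nonlin}
There are $r_0,C>0$ and $\beta\in(0,1)$ such that for $\|\gamma\|<r_0$ the equation $\mathcal F(W)=(0,0,\gamma',0)$ has a unique small solution $W[\gamma]$. The map $\gamma\mapsto W[\gamma]$ is holomorphic, takes real data to real solutions, commutes with translations in $\tau$, and satisfies $\|W[\gamma]\|\le C\|\gamma\|$. With $\rho(\tau)=1/\cosh(\beta\tau)$,
\begin{equation}\label{local}
\big\|\rho\,(W[\gamma]-W[\tilde\gamma])\big\|\le C\|\rho\,(\gamma-\tilde\gamma)\|\quad\text{for}\quad\|\gamma\|,\|\tilde\gamma\|<r_0 .
\end{equation}
\end{lemma}
\begin{proof}
Everything except \eqref{local} follows from Lemma \ref{lin} and the holomorphic inverse function theorem. Let $V=W[\gamma]-W[\tilde\gamma]$ and $\mathcal N=\mathcal F-\mathcal L$. Since $\rho'=-\beta\tanh(\beta\tau)\rho$,
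\[
\|\mathcal L(\rho V)-\rho\mathcal LV\|\le C\beta\|\rho V\|.
\]
By \eqref{F}, each term of $\mathcal N(W[\gamma])-\mathcal N(W[\tilde\gamma])$ is a component of $V$ or one of its first derivatives, multiplied by a coefficient of norm at most $Cr_0$. No derivative occurs in the boundary terms. Therefore
\[
\|\rho V\|\le C\|\mathcal L(\rho V)\|\le C\|\rho(\gamma-\tilde\gamma)\|+C(\beta+r_0)\|\rho V\|,
\]
with $C$ independent of $\beta$ and $r_0$. We choose these two constants small and absorb the last term.
\end{proof}

\begin{lemma}\label{obst}
Let $\gamma$ be real and small, and let $h=x_0(1+\eta)$ be given by $W[\gamma]$. Then \eqref{planar} has a solution $u$ with gradient $(A,B)$. Define $v=u-\psi-\gamma$ for $|x|\le h$ and $v=0$ for $h\le|x|\le\pi$, and extend $v$ with period $2\pi$ in $x$. Then $v\in C^{1,1}(\R^2)$ and
\begin{equation}\label{quad}
C^{-1}(h-|x|)^2\le-v\le C(h-|x|)^2\quad\text{for}\quad|x|\le h .
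\end{equation}
Moreover $\Delta(\psi+\gamma)\ge\frac12$ on $\{v=0\}$, and $\psi+\gamma+v$ is subharmonic on $\R^2$ and harmonic on $\{v<0\}$.
\end{lemma}
\begin{proof}
The first two equations of the system say that $A\,dx+B\,d\tau$ is closed and co-closed. Let $u$ be a primitive; it is harmonic and even in $x$. By the other two equations, $u-\psi-\gamma$ has zero gradient along the curve $x=h(\tau)$. It vanishes there after we add a constant to $u$. This proves \eqref{planar}, and $v\in C^{1,1}$ follows.

We have $\|u-\psi(x_0)\|_{C^2}\le C\|\gamma\|$. Hence $-2\le v_{xx}\le-\frac12$ for $x_0-\frac14\le|x|\le h$, while $v=\psi(x_0)-\psi(x)+O(\|\gamma\|)\le-C^{-1}$ for $|x|\le x_0-\frac14$. This gives \eqref{quad}. The last assertions hold because $\psi''=1-x_0\cos x$ is $2\pi$-periodic and $\psi''\ge1$ on $[x_0,\pi]$.
\end{proof}

We now take quasi-periodic data. Let
\begin{equation}\label{g}
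g(t,p)=\frac{9}{(5-4\cos t)(5-4\cos p)}=\sum_{j,m\in\Z}2^{-|j|-|m|}e^{i(jt+mp)} .
\end{equation}
For $y\in I=(-2,2)$ and small $\ep$, put $\gamma(\tau)=\ep g(t+\tau,p-y\tau)$. We denote the values at $\tau=0$ of the corresponding functions by $h(t,p,y)$, $u(x,t,p,y)$, $v(x,t,p,y)$, and so on, suppressing $\ep$. They have period $2\pi$ in $t$ and $p$. By translation invariance, for fixed $q$ and $y$,
\begin{equation}\label{cov}
(x,t)\mapsto v(x,t,q-yt,y)\ \text{ is the function $v$ associated with }\ \gamma(\tau)=\ep g(\tau,q-y\tau),
\end{equation}
and similarly for the other functions. In particular $\partial_\tau$ corresponds to $D=\partial_t-y\partial_p$.

\begin{lemma}\label{gev}
There is $\ep_0>0$ such that $h$ is smooth in $y\in I$ and holomorphic in $(\ep,t,p)$ on $\mathcal U=\{|\ep|<\ep_0,\ |\im t|<\frac14,\ |\im p|<\frac14\}$, with
\begin{equation}\label{gevest}
|\partial_y^k(h-x_0)|\le|\ep|\,C^{k+1}(k!)^2,\qquad k\ge0 .
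\end{equation}
For real $\ep$, the function $h$ is of class $G^2$ on $\R^2\times I$, the function $u$ is smooth on $\Sigma=\{|x|\le h(t,p,y)\}$, and
\begin{equation}\label{small}
\|h-x_0\|_{C^k}+\|u-\psi(x_0)\|_{C^k(\Sigma)}\le C_k|\ep| .
\end{equation}
\end{lemma}
\begin{proof}
For $N\ge1$ choose cut-off functions $\chi_N$ with uniformly bounded $C^3$ norms, equal to $1$ on $[-N,N]$ and supported in $[-N-1,N+1]$. Let $\chi_0=0$. The function $g$ is holomorphic for $|\im t|,|\im p|<\log2$. If $(\ep,t,p)\in\mathcal U$, $y\in\C$ and $\dist(y,I)<1/(8N)$, then $|\im(p-y\tau)|\le\frac12$ on the support of $\chi_N$. On this set $\chi_N\gamma$ depends holomorphically on $(\ep,t,p,y)$, and $\|\chi_N\gamma\|\le C|\ep|$. Hence $W_N=W[\chi_N\gamma]$ and $W_{N-1}$ are holomorphic there, and \eqref{local} gives
\[
\|\rho(W_N-W_{N-1})\|\le C|\ep|e^{-\beta N}.
\]
For $y\in I$, \eqref{local} also gives $\rho W_N\to\rho W[\gamma]$. By Cauchy's estimates and the inequality $N^ke^{-\beta N/2}\le(2/\beta)^kk!$,
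\[
\sum_{N\ge1}\|\partial_y^k\rho(W_N-W_{N-1})\|\le C|\ep|\,k!\sum_{N\ge1}(8N)^ke^{-\beta N}\le|\ep|\,C^{k+1}(k!)^2 .
\]
Evaluation at $\tau=0$ proves \eqref{gevest}, and Cauchy's estimates in $(t,p)$ give $h\in G^2$.

The same bound shows that all $(t,p,y)$-derivatives of $A$ and $B$ are continuous and $O(\ep)$ for $|s|\le x_0$. The equations
\[
A_s-s(D\eta)B_s=-(1+\eta)DB,\qquad s(D\eta)A_s+B_s=(1+\eta)DA
\]
can be solved for $A_s$ and $B_s$. By induction on the number of $s$-derivatives, all mixed derivatives are continuous and $O(\ep)$. Finally,
\[
u=\psi(h)+\ep g-\int_x^hA(x_0x'/h,t,p,y)\,dx',
\]
which gives \eqref{small}.
\end{proof}

To see that the exponent $2$ is exact, we need a standard fact from pluripotential theory.

\begin{lemma}\label{polar}
Let $\Theta_k$, $k\ge1$, be holomorphic on a domain $\mathcal V\subset\C^N$, with $|\Theta_k|\le C^k$. Suppose $|\Theta_k|^{1/k}\to0$ on a subset of $\mathcal V\cap\R^N$ of positive Lebesgue measure. Then $|\Theta_k|^{1/k}\to0$ locally uniformly in $\mathcal V$.
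\end{lemma}
\begin{proof}
The psh functions $k^{-1}\log|\Theta_k|$ are uniformly bounded above. If they do not tend to $-\infty$ locally uniformly, a subsequence converges in $L^1_{\rm loc}$ to a psh function $\Theta\not\equiv-\infty$. Since negligible sets are pluripolar \cite{BT}, the upper limit of this subsequence equals $\Theta$ outside a pluripolar set. So the set where $|\Theta_k|^{1/k}\to0$ is pluripolar. But a pluripolar set meets $\R^N$ in a set of measure zero.
\end{proof}

\begin{lemma}\label{notgev}
For almost every $\ep\in(-\ep_0,\ep_0)$, there is no nonempty open subset of $\R^2\times I$ on which $h$ is of class $G^s$ with $s<2$.
\end{lemma}
\begin{proof}
By Lemma \ref{lin} and \eqref{g},
\[
h_1:=\partial_\ep h|_{\ep=0}=\sum_{j,m}2^{-|j|-|m|}M(j-my)e^{i(jt+mp)} .
\]
The partial fraction expansion $M(\lambda)=\frac4\pi\sum_{l=1,3,5,\dots}\lambda^2/(l^2+\lambda^2)$ shows that $|M^{(k)}(0)|\ge k!$ for even $k\ge2$. Fix $y_*=a/b\in I$ with $a,b\in\Z$ and $b\ge1$. For even $k\ge2$, the Fourier coefficient of index $(j,m)=(ka,kb)$ gives
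\begin{equation}\label{lower}
\sup_{(t,p)\in\R^2}|\partial_y^kh_1(t,p,y_*)|\ge2^{-k(|a|+b)}(kb)^k\,k!\ge2^{-k(|a|+b)}(k!)^2 .
\end{equation}
Let $\Theta_k(\ep,t,p)=\partial_y^kh(t,p,y_*)/(k!)^2$. By \eqref{lower} and Cauchy's estimate in $\ep$, $|\Theta_k|^{1/k}$ does not tend to $0$ locally uniformly in $\mathcal U$. By \eqref{gevest} and Lemma \ref{polar}, the Borel set $E(y_*)$ of real $(\ep,t,p)$ at which $|\Theta_k|^{1/k}\to0$ has measure zero.

By Fubini's theorem, for almost every $\ep$ the $\ep$-slice of $E(y_*)$ has measure zero for all rational $y_*\in I$. If $h$ were $G^s$ on an open set with $s<2$, one of these slices would contain an open set.
\end{proof}

\section{Non-analyticity of the free boundary}
In this section $\ep$ is real, small, and outside the exceptional set of Lemma \ref{notgev}. Write $z=x+it$ and $\zeta=\xi+i\theta$. Let $X$ be the quotient of $\C^2\times\mathbb P^1$ by the four commuting maps which send $(z,\zeta,w)$ to
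\begin{equation}\label{deck}
(z+2\pi,\zeta,w),\quad(z,\zeta+2\pi,w),\quad(z+2\pi i,\zeta,e^{i\zeta}w),\quad(z,\zeta+2\pi i,e^{iz}w).
\end{equation}
This is the projective completion of a line bundle over a product of two elliptic curves, so $X$ is projective. The functions
\[
\sigma=\pi\log|w|^2+t\theta,\qquad \mu=\frac{e^{\sigma/\pi}}{1+e^{\sigma/\pi}}
\]
are invariant under \eqref{deck}, and $\mu:X\to[0,1]$ is real analytic. Set
\[
\varphi=\frac{\theta^2}2+t^2-\pi\log(1-\mu),\qquad\omega=\ddb\varphi .
\]
The maps \eqref{deck} change $\varphi$ by pluriharmonic functions. Near $w=\infty$ we use the potential
\begin{equation}\label{infty}
\varphi-\pi\log|w|^2=\frac{\theta^2}2+t^2+t\theta-\pi\log\mu .
\end{equation}
Thus $\omega$ is a real analytic form on $X$, and
\[
\omega=\ddb\Big(\frac{\theta^2}2+t^2\Big)+\mu\,\ddb(t\theta)+\frac{\mu(1-\mu)}\pi\,i\partial\sigma\wedge\bar\partial\sigma .
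\]
The sum of the first two terms is positive in $(z,\zeta)$, since $\mu^2<2$. The last term is nonnegative, and it is positive on the fibres $\mathbb P^1$. So $\omega$ is a K\"ahler form.

Let $\kappa(y)=2-y^2$ and
\[
H_0=\kappa(y)\big(x_0\cos x+\ep g(t,p)\big),\qquad H_1=H_0+\kappa(y)\,v(x,t,p,y).
\]
For $H=H_0$ or $H_1$, define a function on $X$ by the partial Legendre transform
\begin{equation}\label{T}
\mathcal TH=\max_{p\in\R,\ 0\le y\le1}\Big\{H(x,t,p,y)-\frac{(p-\theta)^2}2-\pi y\log\frac y\mu-\pi(1-y)\log\frac{1-y}{1-\mu}\Big\}.
\end{equation}
For $\mu\in\{0,1\}$ this means that $y=\mu$ and the logarithmic terms are omitted. We set
\[
f=\mathcal TH_0,\qquad U=\mathcal TH_1,
\]
and we shall prove that $U$ is the envelope \eqref{env} of $f$.

\begin{lemma}\label{leg}
The maximum in \eqref{T} is attained at a unique point $(p,y)$, which depends continuously on $(x,t,\theta,\mu)\in\R^3\times[0,1]$. For $H=H_0$, the maximizer and $f$ are real analytic, and $(x,t,\theta,\mu)\mapsto(x,t,p,y)$ is an analytic diffeomorphism.
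\end{lemma}
\begin{proof}
The function $v=u-\psi-\ep g$ is smooth on $\Sigma$ and vanishes with its gradient on $\{|x|=h\}$. By \eqref{small}, both choices of $H$ are bounded in $C^{1,1}$ uniformly in $\ep$, and
\[
|H_p|+|H_{pp}|+|H_{py}|\le C|\ep|,\qquad|H_{yy}|\le\pi+C|\ep|\le4 .
\]
Here we used that for $\ep=0$ the quotient $H/\kappa$ depends only on $x$ and has modulus at most $x_0$. The second $y$-derivative of the logarithmic terms is $-\pi/(y(1-y))\le-4\pi$. Hence the expression in braces is strictly concave. For $0<\mu<1$ its slope in $y$ is infinite at $y=0,1$, so the maximum is interior. For every $\mu\in[0,1]$, the maximizer is therefore the unique solution in $\R\times[0,1]$ of
\begin{equation}\label{crit}
\theta=p-H_p,\qquad\mu=\frac yJ,\qquad\text{where}\quad J=y+(1-y)e^{H_y/\pi}.
\end{equation}
Continuity follows from uniqueness and the boundedness of $p-\theta$. On each region where $H$ is smooth,
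\begin{equation}\label{jac}
\det\frac{\partial(\theta,\mu)}{\partial(p,y)}=\frac{e^{H_y/\pi}}{J^2}\Big(1-\frac{y(1-y)}\pi H_{yy}\Big)+O(\ep)\ge C^{-1},\qquad0\le y\le1 .
\end{equation}
Substituting \eqref{crit} in \eqref{T}, we get
\begin{equation}\label{value}
\mathcal TH=H-\tfrac12H_p^2-\pi\log J+(1-y)H_y,\qquad\partial_\mu\mathcal TH=\pi J\big(1-e^{-H_y/\pi}\big).
\end{equation}
These formulas have no singularity at $y=0,1$. For $H=H_0$, the analytic inverse function theorem completes the proof.
\end{proof}

Denote the two maximizers by $(p_f,y_f)$ and $(p_U,y_U)$. Let $\Omega=\{U<f\}$ and $\Gamma=\partial\Omega$. We represent points of $X$ with $|x|\le\pi$.

\begin{lemma}\label{contact}
We have $U\le f$ and
\begin{equation}\label{Omega}
\Omega=\{|x|<h(t,p_f,y_f)\}=\{|x|<h(t,p_U,y_U)\}.
\end{equation}
The set $\Gamma$ is a $G^2$ hypersurface, and no nonempty open subset of it is $G^s$ with $s<2$. Moreover $U|_{\bar\Omega}\in C^\infty(\bar\Omega)$ and {\rm(III)} holds.
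\end{lemma}
\begin{proof}
Testing each maximum with the maximizer of the other one gives
\begin{equation}\label{sandwich}
-\kappa(y_U)\,v(x,t,p_U,y_U)\le f-U\le-\kappa(y_f)\,v(x,t,p_f,y_f).
\end{equation}
If $v$ vanishes at one of the two maximizers, then so does its gradient. That point then solves \eqref{crit} for both $H_0$ and $H_1$, and the two maximizers coincide. Together with \eqref{quad} and \eqref{sandwich}, this proves $U\le f$ and \eqref{Omega}.

The $x$-derivative of $h(t,p_f,y_f)$ is $O(\ep)$. So $\Gamma=\{|x|=h(t,p_f,y_f)\}$, and this is a $G^2$ hypersurface by Lemmas \ref{gev} and \ref{leg}. Where $0<\mu<1$, the functions $(x,t,\xi,p_f,y_f,\arg w)$ are local analytic coordinates, in which $\Gamma$ is the graph $x=\pm h(t,p,y)$. Such points are dense in $\Gamma$, so Lemma \ref{notgev} gives the assertion about $G^s$.

Near any point of $\Sigma$, extend $H_1|_\Sigma$ to a smooth function. On $\bar\Omega$, the continuous map $(p_U,y_U)$ solves \eqref{crit} for this extension. By \eqref{jac} and \eqref{value}, $(p_U,y_U)$ and $U$ are smooth on $\bar\Omega$, and the first derivatives of $(p_U,y_U)$ are bounded uniformly in $\ep$. Hence near $\Gamma$ both $h(t,p_U,y_U)-|x|$ and $h(t,p_f,y_f)-|x|$ have $x$-derivative $\mp1+O(\ep)$. Both vanish on $\Gamma$, so they are comparable to $\dist(\cdot,\Gamma)$ in $\Omega$. Now (III) follows from \eqref{quad} and \eqref{sandwich}.
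\end{proof}

\begin{lemma}\label{levi}
The function $U$ is $\omega$-psh, properties {\rm(I)} and {\rm(II)} hold, and $U$ is the envelope of $f$.
\end{lemma}
\begin{proof}
Let $0<\mu<1$ and $G(y)=\pi y\log y+\pi(1-y)\log(1-y)$. The logarithmic terms in \eqref{T} add up to $y\sigma-G(y)+\pi\log(1-\mu)$. Substituting $p=q-yt$, we obtain $\varphi+\mathcal TH_j=\max_{q,y}\Phi_j$, where
\begin{equation}\label{Phi}
\Phi_j=\Big[q(\theta+yt)+\pi y\log|w|^2-\frac{q^2}2-G(y)\Big]+\Big[\kappa(y)\frac{t^2}2+H_j(x,t,q-yt,y)\Big].
\end{equation}
Fix $(q,y)$. The first bracket is pluriharmonic, and the second depends only on $z$. Since $t^2-x^2$ is harmonic, \eqref{cov} and Lemma \ref{obst} apply to the second bracket. For $j=1$ it is subharmonic, and harmonic where $v<0$. For $j=0$ its Laplacian is at least $\frac12$ where $v=0$. In particular $\varphi+U$ is a continuous supremum of psh functions. As $U$ is continuous on $X$, it is also $\omega$-psh across $\{w=0\}$ and $\{w=\infty\}$.

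If a smooth function $\Phi(Z,a)$ has a nondegenerate maximum in the real variables $a$, then differentiation of $\Phi_a=0$ gives
\begin{equation}\label{hess}
\ddb\max_a\Phi=\ddb\Phi+\sum_{l,m}\big((-\Phi_{aa})^{-1}\big)_{lm}\,i\,\partial\Phi_{a_l}\wedge\bar\partial\Phi_{a_m},
\end{equation}
where $a$ is held fixed on the right. Take $a=(q,y)$ in \eqref{Phi}. Modulo $dz$, we have $\partial\Phi_q=d\zeta/(2i)$ and $\partial\Phi_y=\pi\,dw/w$. So $dz,\partial\Phi_q,\partial\Phi_y$ are linearly independent. On $X\setminus\Omega$, the term $\ddb\Phi_0$ is a positive multiple of $i\,dz\wedge d\bar z$. On $\bar\Omega$, with derivatives taken from inside, $\ddb\Phi_1=0$. This proves (I) and (II) for $0<\mu<1$.

At $w=0$ we have $\mu=|w|^2e^{t\theta/\pi}+O(|w|^4)$, so the complex Hessian of $\varphi+\mathcal TH_j$ is block diagonal. By \eqref{value}, its $w\bar w$ entry is a positive multiple of $\pi+\partial_\mu\mathcal TH_j=\pi e^{H_y/\pi}>0$. Its $(z,\zeta)$ block is given by \eqref{hess} with $a=q$ and $y=0$. This block is positive on $X\setminus\Omega$ for $j=0$, and has rank one on $\bar\Omega$ for $j=1$. At $w=\infty$ we argue in the same way, using \eqref{infty}, $y=1$ and $\pi-\partial_\mu\mathcal TH_j=\pi e^{-H_y/\pi}>0$.

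Finally we use the domination principle \cite[Corollary 2.5]{BEGZ}: if $U$ and $V$ are $\omega$-psh, $U$ is bounded, and $V\le U$ almost everywhere for the measure $(\omega+\ddb U)^n$, then $V\le U$ on $X$. By (II), this measure vanishes on $\Omega$. Every competitor $V$ in \eqref{env} satisfies $V\le f=U$ on $X\setminus\Omega$. Hence $V\le U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
For $n=3$, combine Lemmas \ref{leg}--\ref{levi}. For $n>3$, take $X\times\mathbb P^{n-3}$ with the sum of $\omega$ and the Fubini-Study form, and pull back $f$. Restricting competitors to the slices $X\times\{{\rm pt}\}$ shows that the envelope is the pull-back of $U$. All the stated properties persist.
\end{proof}

To transfer the example to $\C^n$, we must cut $U$ off without destroying plurisubharmonicity. This is possible because the evenness of $u$ in $x$ keeps $\xi$ bounded along each leaf of the Monge-Amp\`ere foliation.

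\begin{proof}[Proof of Theorem \ref{thm2}]
\emph{Step 1. The weight.} Let $n=3$. The map $Z=(e^z,e^\zeta,we^{-z\zeta/2\pi})$ identifies the quotient of $\C^3$ by the last two maps in \eqref{deck} with $\widetilde X=(\C^*)^2\times\C$. Thus $\widetilde X$ is a $\Z^2$-covering of $X\setminus\{w=\infty\}$, and $\sigma=\pi\log|Z_3|^2+x\xi$. The function
\[
\hat\varphi=\frac{\xi^2}2+x^2+\pi\log(1+e^{\sigma/\pi})+\frac{x+\xi}3
\]
is a potential of $\omega$ on $\widetilde X$. Put $Q=\hat\varphi+f$ on $\widetilde X$ and $Q=+\infty$ elsewhere. Then
\[
Q\ge\frac{x^2+\xi^2}6+\frac{x+\xi}3+2\pi\log^+|Z_3|-C,
\]
which gives the required continuity and growth.

Let $V\le Q$ be psh. The regularized supremum of the deck translates of $V-\hat\varphi$ is $\omega$-psh and at most $f$. It descends to $X\setminus\{w=\infty\}$ and extends to $X$, so it is at most $U$. Hence
\begin{equation}\label{upper}
V_Q\le\hat\varphi+U\quad\text{on}\quad\widetilde X .
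\end{equation}

\emph{Step 2. A function constant on the leaves.} For $Z_3\ne0$ we can write
\begin{equation}\label{slices}
\hat\varphi+U=\max_{0\le y\le1}\big\{e_y+\pi y\log|Z_3|^2-G(y)\big\}+\frac{x+\xi}3,
\end{equation}
where
\[
e_y=\frac{(\xi+yx)^2}2+\kappa(y)\frac{x^2}2+\max_p\Big\{H_1(x,t,p,y)-\frac{(p-\theta)^2}2\Big\}
\]
is a $C^{1,1}$ function on $(\C^*)^2$. Fix $y$, let $p=p(x,t,\theta)$ be the maximizer, and restrict to $|x|\le2$. As in Lemma \ref{contact}, the region $\Omega_y=\{|x|<h(t,p,y)\}$ is bounded by two smooth graphs over $(t,\theta)$, which are $O(\ep)$-close in $C^3$ to $x=\pm x_0$. The function $e_y$ is smooth on each side of them.

Up to a pluriharmonic function, $e_y$ equals $\max_q\Phi_1$. Let
\[
\alpha=\partial(\Phi_1)_q=\frac{d\zeta+y\,dz}{2i}+O(\ep)\,dz .
\]
By \eqref{hess}, the Levi form of $e_y$ satisfies
\begin{equation}\label{leviy}
{\rm Lev}(e_y)\ge\tfrac12|\alpha|^2\ \text{ in }\Omega_y,\qquad{\rm Lev}(e_y)\ge\tfrac12|\alpha|^2+\tfrac18|dz|^2\ \text{ outside }\bar\Omega_y .
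\end{equation}

On $\Sigma$ put $\tilde u=-\int_0^xDu_p\,dx'$. For fixed $q$, the function $u_p(x,t,q-yt,y)$ is harmonic in $z$ and even in $x$, so $\tilde u(x,t,q-yt,y)$ is its harmonic conjugate. Therefore
\[
\Lambda_q=-i(\zeta+yz)-q+\kappa(y)\,(u_p+i\tilde u)(x,t,q-yt,y)
\]
is holomorphic, and $\re\Lambda_q=(\Phi_1)_q$. On $\bar\Omega_y$ define
\[
r=\xi+yx-\kappa(y)\,\tilde u(x,t,p(x,t,\theta),y).
\]
Each point of $\Omega_y$, with maximizer $q$, lies on a holomorphic curve $\{\Lambda_q={\rm const}\in i\R\}$, which is tangent to $\ker\alpha$. Along this curve the maximizer remains $q$, and $r=-\im\Lambda_q$ is constant. So $\partial r$ and ${\rm Lev}(r)$ vanish on $\ker\alpha$. By \eqref{small}, $r-\xi-yx$ is $O(\ep)$ in $C^2$. Consequently
\begin{equation}\label{r}
|\partial r|\le C|\alpha|,\qquad|{\rm Lev}(r)|\le C\big(|\alpha|^2+|\alpha||dz|\big)\quad\text{in}\quad\Omega_y .
\end{equation}
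Extend $r$ to $\{|x|\le2\}\subset(\C^*)^2$ so that $r-\xi-yx$ is still $O(\ep)$ in $C^2$.

\emph{Step 3. The cut-off.} We choose small constants in the order $\delta,\delta_1,\ep$. Let
\[
\mathcal R_y=\{|x|\le x_0+3\delta,\ |\xi+yx|\le3\delta\}.
\]
Let $0\le\chi\le1$ be smooth, equal to $0$ on $[-\delta,\delta]$ and to $1$ outside $[-2\delta,2\delta]$. On $\mathcal R_y$ put
\[
E=\chi(r)^2(x^2-9)-\chi\big((|x|-x_0)^+\big)\le0 .
\]
The second term vanishes in $\Omega_y$. There \eqref{r} gives
\[
{\rm Lev}(E)\ge\tfrac12\chi(r)^2|dz|^2-C\chi(r)|\alpha||dz|-C|\alpha|^2\ge-C'|\alpha|^2,
\]
with $C'$ depending only on $\delta$. Also $E$ is bounded in $C^2$ by a constant depending only on $\delta$. By \eqref{leviy}, $e_y+\delta_1E$ is psh in $\mathcal R_y$ for some $\delta_1>0$ independent of $\ep$ and $y$. Moreover $E\le-1$ near $\partial\mathcal R_y$, and $E=0$ on
\[
\mathcal R_y'=\{|x|<x_0+\delta,\ |\xi+yx|<\delta/2\}.
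\]

Let $e_y^0$ be the function $e_y$ for $\ep=0$. It equals $\frac12(\xi+yx)^2+\kappa(y)(\psi+v|_{\ep=0})$, so it is a convex function of $(x,\xi)$ whose gradient is $O(\delta)$ on $\mathcal R_y$. We have $|e_y-e_y^0|\le C|\ep|<\delta_1/4$ everywhere. Let $T_y$ be the supremum of the tangent planes of $e_y^0$ at points of $\mathcal R_y$, and define
\[
\tilde e_y=\begin{cases}\max\{e_y+\delta_1E,\ T_y-\delta_1/2\}&\text{in }\mathcal R_y,\\ T_y-\delta_1/2&\text{elsewhere}.\end{cases}
\]
Near $\partial\mathcal R_y$ the second entry of the maximum is the larger one, so $\tilde e_y$ is psh on $(\C^*)^2$. We have $\tilde e_y\le e_y$, with equality on $\mathcal R_y'$. For small $\delta$ we also have $\tilde e_y\le C+(|x|+|\xi|)/20$.

\emph{Step 4. Conclusion.} For $0<y<\delta$, the function
\[
V_y=\tilde e_y+\pi y\log|Z_3|^2-G(y)+\frac{x+\xi}3
\]
satisfies $V_y\le C+(\frac{23}{30}+2\pi\delta)\log^+|Z|\le C+\frac9{10}\log^+|Z|$. It therefore extends to a psh function on $\C^3$, and $V_y\le Q$ by \eqref{slices}. So $V_y\le V_Q$. Consider the open set
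\[
O=\{Z\in\widetilde X:\ 0<y_U<\delta,\ |x|<x_0+\delta,\ |\xi+y_Ux|<\delta/2\}.
\]
At a point of $O$ we have $V_y=\hat\varphi+U$ for $y=y_U$. With \eqref{upper}, this gives $V_Q=\hat\varphi+U$ on $O$. Hence in $O$ the droplet coincides with the preimage of $X\setminus\Omega$. The set $O$ meets the preimage of $\Gamma$, because $y_U=y_f$ and $\xi$ are free coordinates on it. Theorem \ref{thm1} now gives the result for $n=3$.

For $n>3$ take the weight $Q(Z)+|Z'|^2$, $Z'\in\C^{n-3}$. The bound \eqref{upper}, with $|Z'|^2$ added, holds on each slice $Z'={\rm const}$. For the opposite bound, add to $V_y$ the psh function equal to $|Z'|^2$ for $|Z'|\le\delta$ and to $\delta^2(1+2\log(|Z'|/\delta))$ for $|Z'|\ge\delta$. The result follows on $O\times\{|Z'|<\delta\}$.
\end{proof}

\section{Non-smoothness of the free boundary}
We now replace the shear $p=q-yt$ by a hyperbolic monodromy. As before, $z=x+it$.

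\begin{lemma}\label{family}
There are a projective threefold $X$, a morphism $\varpi:X\to\mathbb P^1$, a matrix $R\in SL_2(\Z)$ with $|\tr R|>2$, and an $R^T$-invariant lattice $\Lambda\subset\mathbb Q^2$ such that the following holds for every large $L$.
\begin{itemize}
\item[\rm(1)] The annulus $\{|x|<4\}/iL\Z$ embeds in $\mathbb P^1$. Its preimage is the quotient of $\{|x|<4\}\times\C^2$ by $(z,w)\mapsto(z+iL,Rw)$ and by a lattice of translations $w\mapsto w+l'+\Pi(z)l$, with $l'\in\mathbb Q^2$ and $l\in\Lambda$. Here $\Pi$ is holomorphic and symmetric, $Y=\im\Pi>0$, and $\Pi(z+iL)=R\Pi(z)R^T$.
\item[\rm(2)] There are a K\"ahler form $\omega$, a function $f_*\in C^\infty(X)$ and $K>0$ such that $\omega+\ddb f_*>0$ outside $\{|x|<x_0\}$, and on $\{|x|\le2\}$,
\[
\omega=\ddb\Big(\frac12\im w\cdot Y^{-1}\im w+\frac K2x^2\Big),\qquad f_*=Kx_0\cos x .
\]
\end{itemize}
\end{lemma}
\begin{proof}
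The modular curve of full level $3$ is $\mathbb P^1$ minus four points. Let $\mathcal A$ be the fibre square of the universal elliptic curve over it. Choose a simple closed geodesic in the base. Its monodromy $P\in SL_2(\Z)$ on the homology of the elliptic curve is hyperbolic, so $N=(\tr P)^2-4>0$. After rescaling the coordinate, a collar of the geodesic contains $\{|x|<4\}/iL\Z$ for every large $L$.

Let $\mathcal M=\mathcal O(N\cdot0)\boxtimes\mathcal O(0)$ on $\mathcal A$, where $0$ is the zero section. It defines the polarization $N\det\oplus\det$ on the fibre homology $\Z^2\oplus\Z^2$. The matrix $P'=2P-(\tr P)\,{\rm Id}$ commutes with $P$ and has determinant $-N$. So the graphs of $P'$ and $-P'$ are transverse Lagrangian lattices, both invariant under the monodromy. Take a basis of the first as a complex basis of the universal cover of each fibre, and take the dual rational basis of the second. The Riemann bilinear relations give the period matrix $\Pi$. The monodromy acts on the two bases by $R=P^{\pm1}$ and $R^{-T}$. This proves (1).

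Write $w=a+\Pi b$ with $a,b\in\R^2$. A direct computation gives
\[
\ddb\big(\tfrac12\im w\cdot Y^{-1}\im w\big)=\tfrac12(da_1\wedge db_1+da_2\wedge db_2).
\]
This is a multiple of the Betti form, the flat extension of the polarization. The classical metric on $\mathcal M$ defined by theta functions has as its curvature a positive multiple of this form, plus a form pulled back from the base (see \cite{Mok}).

Embed $\mathcal A$ by a power of $\mathcal M$ in the product of a projective space and the base, take the closure, and resolve its singularities over the four cusps. This gives $X$, together with a relatively ample extension of a power of $\mathcal M$. The extension has a smooth metric whose curvature is positive on $\ker d\varpi$. Glue it to the theta metric with a cut-off function on the base; positivity on $\ker d\varpi$ is preserved. After scaling and subtracting a form from the base, we get a closed $(1,1)$-form $\omega_0$ which is positive on $\ker d\varpi$ and equals $\ddb(\frac12\im w\cdot Y^{-1}\im w)$ for $|x|\le3$. By compactness, there is an area form $\vartheta_0$ on $\mathbb P^1$ such that $\omega_0+\varpi^*\vartheta>0$ wherever $\vartheta\ge\vartheta_0$.

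Choose $K$ with $K\ddb(x^2/2)>\vartheta_0$ for $|x|\le3$. Let $f_*$ be a smooth function of $x$, supported in $\{|x|<3\}$ and equal to $Kx_0\cos x$ for $|x|\le\frac52$. Then $\ddb f_*\ge0$ for $x_0\le|x|\le\frac52$. Choose $\vartheta\ge\vartheta_0$ equal to $K\ddb(x^2/2)$ for $|x|\le2$, and so large for $\frac52\le|x|\le3$ that $\vartheta+\ddb f_*\ge\vartheta_0$ there. Then $\omega=\omega_0+\varpi^*\vartheta$ satisfies (2).
\end{proof}

Let $\nu>1$ be the spectral radius of $R$. Fix $m_0\in\R^2\setminus\{0\}$ with $m_0\cdot\Lambda\subset2\pi\Z$, and let $m_j=R^jm_0$. The eigendirections of $R$ are irrational, so $m_0$ has a nonzero expanding component. Comparing expanding components gives
\begin{equation}\label{sep}
|m_j|\le C\nu^{|j|},\qquad |m_j|\ge C^{-1}\nu^j,\qquad|m_j\pm m_l|\ge C^{-1}\nu^j\quad(l\ne j).
\end{equation}
Given $k$, fix a large $L$ with $\beta L>(k+1)\log\nu$. In place of \eqref{g}, we take
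\[
g(t,q)=\sum_{j\in\Z}e^{-(t-jL)^2}\cos(m_j\cdot q),\qquad q\in\R^2 .
\]
This function is smooth and $\Lambda$-periodic in $q$, and $g(t+L,R^{-T}q)=g(t,q)$. Let $h(t,q)$, $u(x,t,q)$ and $v(x,t,q)$ be the values at $\tau=0$ of the functions associated with $\gamma(\tau)=\ep g(t+\tau,q)$. They have the same invariance as $g$, and $h$ is bounded and holomorphic in small $\ep$.

\begin{lemma}\label{weier}
For small real $\ep$, the functions $h-x_0$ and $u-\psi(x_0)$, the latter on $\{|x|\le h\}$, are of class $C^{k+1}$, with norms $O(\ep)$ for $t$ in a bounded interval. For almost every small $\ep$, $h$ is not $C^\infty$ on any nonempty open set.
\end{lemma}
\begin{proof}
Let $\gamma_N$ be the part of $\gamma$ with $|j|\le N$. It is holomorphic, with norm $O(\ep)$, for $|\im t|<1$ and $|\im q|<\nu^{-N}$. For bounded $\re t$, \eqref{local} gives
\[
\|\rho(W[\gamma_N]-W[\gamma_{N-1}])\|\le C|\ep|e^{-\beta LN}.
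\]
Since $\sum_Ne^{-\beta LN}\nu^{(k+1)N}<\infty$, Cauchy's estimates control the $(t,q)$-derivatives up to order $k+1$. The $s$-derivatives and $u$ are recovered by the formulas in the proof of Lemma \ref{gev}, now with $D=\partial_t$.

By Lemma \ref{lin},
\[
\partial_\ep h|_{\ep=0}=\sum_j\phi(t-jL)\cos(m_j\cdot q),\qquad\phi(\tau)=\frac1{2\sqrt\pi}\int_\R M(\lambda)e^{-\lambda^2/4+i\lambda\tau}d\lambda .
\]
The only poles of $M$ with $|\im\lambda|\le2$ are the simple poles $\pm i$. Shifting the contour gives $\phi(\tau)=c_0e^{-|\tau|}+O(e^{-2|\tau|})$ with $c_0\ne0$. Fix $t$ and $\chi\in C_c^\infty(\R^2)$ with $\int\chi=1$, and put
\[
\Theta_j(\ep)=\int h(t,q)\chi(q)e^{-im_j\cdot q}\,dq,\qquad j\ge1 .
\]
By \eqref{sep}, $\Theta_j'(0)=\frac12\phi(t-jL)+O(\nu^{-jN})$ for every $N$. Hence $|\Theta_j'(0)|^{1/j}\to e^{-L}>0$. By Lemma \ref{polar} and Cauchy's estimate, $|\Theta_j(\ep)|^{1/j}\to0$ only for real $\ep$ in a null set. On the other hand, this convergence holds whenever $h(t,\cdot)$ is $C^\infty$ near the support of $\chi$. It remains to let $t$ run through $\mathbb Q$, and $\chi$ through a countable family such that every nonempty open set contains the support of one of its members.
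\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Taking products as before, we may assume $n=3$. Choose a small $\ep$ as in Lemma \ref{weier}. On $\{|x|\le2\}$, let $b=Y^{-1}\im w$ and
\[
f_j=\max_{q\in\R^2}\Big\{K\big(x_0\cos x+\ep g(t,q)+j\,v(x,t,q)\big)-\tfrac12(q-b)\cdot Y(q-b)\Big\},\qquad j=0,1 .
\]
The maps in Lemma \ref{family}(1) send $b$ to $R^{-T}b$ and to $b+l$, so $f_0$ and $f_1$ descend to $X$. For estimates it is thus enough to consider $0\le t\le L$. By Lemma \ref{weier}, the expression in braces is uniformly concave in $q$. Denote its maximizer by $q_j$. The functions $f_0$ and $q_0$ are smooth, $(x,t,q_0,\re w)$ are smooth local coordinates, and $f_0\to f_*$ in $C^2$ as $\ep\to0$.

Let $\chi(x)$ be a cut-off function, equal to $1$ for $|x|\le\frac95$ and supported in $\{|x|<2\}$. Put $f=f_*+\chi(f_0-f_*)$. Let $U=f_1$ for $|x|\le\frac95$ and $U=f$ elsewhere. As in \eqref{sandwich},
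\[
-Kv(x,t,q_1)\le f_0-f_1\le-Kv(x,t,q_0),
\]
and $q_0=q_1$ as soon as $v$ vanishes at one of them. Hence $U\le f$ and
\[
\Omega=\{U<f\}=\{|x|<h(t,q_0)\}=\{|x|<h(t,q_1)\}.
\]
By Lemma \ref{weier}, $\Gamma$ is of class $C^{k+1}$ and nowhere $C^\infty$. The implicit function theorem, applied to a $C^{k+1}$ extension of $v|_{\{|x|\le h\}}$, shows that $q_1$ and $U$ are $C^k$ on $\bar\Omega$. The $x$-derivatives of $h(t,q_j)$ are $O(\ep)$, so \eqref{quad} gives (III). Property (I) holds for small $\ep$ by Lemma \ref{family}(2) and continuity.

For $|x|<\frac95$, the sum of $U$ and the potential in Lemma \ref{family}(2) is $\max_q\Phi$, where
\[
\Phi=\im\big(q\cdot w-\tfrac12q\cdot\Pi(z)q\big)+K\big(\psi(x)+\ep g(t,q)+v(x,t,q)\big).
\]
By Lemma \ref{obst}, $\Phi$ is psh for fixed $q$, and pluriharmonic where $v<0$. Together with (I), this shows that $U$ is $\omega$-psh on $X$. Since $\partial\Phi_q=dw/(2i)$ modulo $dz$, formula \eqref{hess} gives (II). The domination principle, used as in Lemma \ref{levi}, shows that $U$ is the envelope of $f$.
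\end{proof}

\begin{thebibliography}{99}
\bibitem{BT} E. Bedford and B. A. Taylor. A new capacity for plurisubharmonic functions. \emph{Acta Math.}, 149, 1982.
\bibitem{Be1} R. Berman. Bergman kernels and equilibrium measures for line bundles over projective manifolds. \emph{Amer. J. Math.}, 131, 2009.
\bibitem{Be2} R. Berman. Bergman kernels for weighted polynomials and weighted equilibrium measures of $\C^n$. \emph{Indiana Univ. Math. J.}, 58, 2009.
\bibitem{BD} R. Berman and J.-P. Demailly. Regularity of plurisubharmonic upper envelopes in big cohomology classes. In \emph{Perspectives in analysis, geometry, and topology}, Progr. Math. 296, 2012.
\bibitem{BEGZ} S. Boucksom, P. Eyssidieux, V. Guedj and A. Zeriahi. Monge-Amp\`ere equations in big cohomology classes. \emph{Acta Math.}, 205, 2010.
\bibitem{Ca} L. A. Caffarelli. The regularity of free boundaries in higher dimensions. \emph{Acta Math.}, 139, 1977.
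\bibitem{CFH} X. Chen, M. Feldman and J. Hu. Geodesic convexity of small neighborhood in the space of K\"ahler potentials. \emph{J. Funct. Anal.}, 279, 2020.
\bibitem{CZ} J. Chu and B. Zhou. Optimal regularity of plurisubharmonic envelopes on compact Hermitian manifolds. \emph{Sci. China Math.}, 62, 2019.
\bibitem{HW} H. Hedenmalm and A. Wennman. Planar orthogonal polynomials and boundary universality in the random normal matrix model. \emph{Acta Math.}, 227, 2021.
\bibitem{Hu} J. Hu. An obstacle for higher regularity of geodesics in the space of K\"ahler potentials. arXiv:1808.03498.
\bibitem{HTW} G. Huang, L. Tang and X.-J. Wang. Regularity of free boundary for the Monge-Amp\`ere obstacle problem. arXiv:2111.10575.
\bibitem{KN} D. Kinderlehrer and L. Nirenberg. Regularity in free boundary problems. \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)}, 4, 1977.
\bibitem{Ki} C. O. Kiselman. The partial Legendre transformation for plurisubharmonic functions. \emph{Invent. Math.}, 49, 1978.
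\bibitem{Ko} H. Komatsu. The implicit function theorem for ultradifferentiable mappings. \emph{Proc. Japan Acad. Ser. A}, 55, 1979.
\bibitem{Mok} N. Mok. Aspects of K\"ahler geometry on arithmetic varieties. \emph{Proc. Sympos. Pure Math.}, 52, Part 2, 1991.
\bibitem{Mo} L. D. Molag. A pluricomplex error-function kernel at the edge of polynomial Bergman kernels. arXiv:2604.04661.
\bibitem{PM} R. P\'erez-Marco. Convergence or generic divergence of the Birkhoff normal form. \emph{Ann. of Math.}, 157, 2003.
\bibitem{RW1} J. Ross and D. Witt Nystr\"om. Harmonic discs of solutions to the complex homogeneous Monge-Amp\`ere equation. \emph{Publ. Math. IH\'ES}, 122, 2015.
\bibitem{RW2} J. Ross and D. Witt Nystr\"om. Homogeneous Monge-Amp\`ere equations and canonical tubular neighbourhoods in K\"ahler geometry. arXiv:1403.3282.
\bibitem{Sa} M. Sakai. Regularity of a boundary having a Schwarz function. \emph{Acta Math.}, 166, 1991.
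\bibitem{To} V. Tosatti. Regularity of envelopes in K\"ahler classes. \emph{Math. Res. Lett.}, 25, 2018.
\end{thebibliography}
\end{document}
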